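\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{algorithmic,algorithm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\les}{\le_{\mathrm s}}
\newcommand{\lec}{\le_{\mathrm c}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sign}{sign}

\title{On Maximal Margin Clustering of Log-Concave\\ and Other Well Connected Clusters}
\author{Claude}
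\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximal Margin Clustering asks for hyperplanes that split unlabeled points in $\R^d$ while staying far from all of them. It is NP-hard, and the known worst case algorithm is polynomial only when the margin is a constant fraction of the \emph{radius} of the data. We show that any constant fraction of the \emph{standard deviation}, typically $\sqrt d$ times less, suffices when no cluster has a bottleneck of its own.

Suppose the points are drawn from a fixed number of clusters, each satisfying a Poincar\'e inequality, and every two clusters are separated by a margin of $\theta$ standard deviations. We recover the clusters to any fixed accuracy in time $d^{\tilde O(1/\theta^2)}$. This covers all log-concave clusters, with arbitrary unknown shapes and covariances. For those we also reach error $\delta$ in time $d^{\poly(1/\theta)}\poly(1/\delta)$. In particular, a halfspace with a margin can be learned without labels under every log-concave distribution. The same method gives an approximation scheme for the Furthest Hyperplane Problem with outliers on log-concave mixtures. Finally, we prove a statistical query lower bound of $d^{\Omega(1/\theta^2)}$ for two Poincar\'e clusters, which matches our exponent up to logarithmic factors.
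\end{abstract}

\section{Introduction}

A Support Vector Machine chooses the hyperplane that separates labeled points by the widest margin. Xu et al.~\cite{Xu} proposed to use the same objective when there are no labels, and called the problem Maximal Margin Clustering (MMC). Karnin, Liberty, Lovett, Schwartz and Weinstein~\cite{KLLSW} began its rigorous study through the Furthest Hyperplane Problem (FHP). Given $x_1,\dots,x_n\in\R^d$, this is the problem
\begin{equation}\label{eq:fhp}
\text{Maximize }\ \theta'\qquad\text{s.t.}\quad \|w\|=1,\qquad |\ip{w,x_i}|\ge\theta'\quad\text{for all } i .
\end{equation}
They proved that FHP has no PTAS unless P${}={}$NP. For points in the unit ball with optimal margin $\theta$ they gave an $n^{O(1/\theta^2)}$ time algorithm, and showed that the exponent is essentially necessary. They also showed that the natural semidefinite relaxation has a large gap, and asked whether it can be strengthened.

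Their algorithm measures the margin against the radius of the data. In high dimension this is very demanding, since data with unit variance in every direction has radius about $\sqrt d$. Take a convex body and delete a slab through its center, one tenth of a standard deviation wide. What remains is two obvious clusters, but the running time bound is exponential in $d$. Can such clusters be found efficiently?

Most work on clustering mixtures does not address this question. Spectral methods for log-concave mixtures~\cite{KSV,AM}, and moment methods for mixtures with a Poincar\'e inequality~\cite{HL,KSS,LL}, need the means to be far apart compared with the spread of the clusters. Affine invariant algorithms are known for Gaussians~\cite{BV,BDJKKV}, and for some other families with certificates of anti-concentration~\cite{BKRTV}. None of these uses a narrow empty slab.

The closest work is that of Cao and Vempala~\cite{CV}, who asked under which distributions a halfspace with a margin can be learned from unlabeled data. They gave a $\poly(d,1/\eps)$ time algorithm for affine images of a product of $d$ \emph{identical symmetric} log-concave factors, where an interval of mass $\eps$ is deleted from one factor. We know of no earlier polynomial time algorithm for a general convex body, even with a slab of constant width.

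We assume only that each cluster is well connected, in the sense that it satisfies a Poincar\'e inequality. This is the assumption behind spectral clustering: a cluster should not itself have a sparse cut. It allows non-convex shapes and exponential tails. By the recent proof of the Kannan--Lov\'asz--Simonovits conjecture~\cite{BKL,BK}, it holds for every log-concave distribution.

\subsection{Results and techniques}

In this overview the number of clusters, their weights and their Poincar\'e constants are fixed. The margin $\theta$ is measured relative to the root mean square distance of the data from the hyperplane, so it is affine invariant.

In Section~\ref{sec:sdp} we describe a strengthened semidefinite program, of degree $\tilde O(1/\theta^2)$ in the normal vectors and degree two in the labels. It looks for a low dimensional subspace of $\R^n$, together with a sum of squares proof that every labeling with a large margin lies close to it. Our main lemma says that such a proof exists. The idea is to replace the label by a polynomial step function of $\ip{w,x}$. The margin makes the gradient of this function small, and the Poincar\'e inequality then makes it nearly constant on each cluster. Such step functions are known to work for subgaussian data~\cite{KKK,RY}, and the Poincar\'e inequality was used in sum of squares proofs in~\cite{KSS}; see also~\cite{Sto}.

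The obstacle is that clusters can have exponential tails, under which polynomials approximate a step only at a logarithmic rate~\cite{BiK}. We avoid this by showing that the Poincar\'e inequality also removes the tails. Every such distribution is a certifiably subgaussian vector plus an error that is small in every direction. The proof runs the proximal sampler~\cite{LST} for a few steps. It uses the contraction estimate of~\cite{CCSW}, and is in the spirit of the forward and backward decomposition of Lyons and Zheng~\cite{LZ}. The decomposition appears only inside the certificate, so the algorithm never computes it.

In Section~\ref{sec:cluster} we obtain our main result, Theorem~\ref{thm:main}. Clusters with pairwise margin $\theta$ are recovered to any fixed accuracy in time $d^{\tilde O(1/\theta^2)}$. If an $\eta$ fraction of the points violates the margin, the error grows by $O(\eta/\theta^2)$. For log-concave clusters and $\eta=0$, Theorem~\ref{thm:lc} reaches any error $\delta$ at a cost polynomial in $1/\delta$. As a corollary, a slab of constant mass deleted from an arbitrary log-concave distribution is learned in polynomial time.

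In Section~\ref{sec:fhp} we return to~\eqref{eq:fhp}. On a large enough sample from any log-concave mixture, separated or not, we find a hyperplane with margin $(1-\delta)\theta$ on a $1-\delta$ fraction of the points. For comparison, the worst case algorithm of~\cite{KLLSW} gives margin $\delta\theta$ on a $1-5\delta$ fraction.

In Section~\ref{sec:hard} we show that statistical query algorithms need $d^{\Omega(1/\theta^2)}$ resources, already for two clusters. For a log-concave distribution with a deleted slab they need $d^{\Omega(\theta^{-2/3})}$. So in this model the fully polynomial bound of~\cite{CV} does not even extend to products of non-identical factors. The proof uses the hidden direction method of Diakonikolas, Kane and Stewart~\cite{DKS}.

\section{Preliminaries and notations}

We write $\|\cdot\|$ for the Euclidean norm and $\preceq$ for the semidefinite order. Logarithms are base~2. The letters $C,c$ denote positive absolute constants, which may change between statements. Throughout, $d\ge2$, $0<\theta\le1$ and $0<\delta\le1/2$, and algorithms are given the parameters in the statements of the theorems.

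\begin{definition}[Poincar\'e, regular]
A distribution $\mu$ on $\R^d$ with finite second moments is \emph{$\lambda$-Poincar\'e} if $\Var_\mu f\le\lambda\,\E_\mu\|\nabla f\|^2$ for every continuously differentiable $f\in L^2(\mu)$. It is \emph{$\lambda$-regular} if also $\|\E_\mu x\|^2\le\lambda$.
\end{definition}

Such a distribution has finite moments of all orders~\cite{BGL}. A \emph{mixture} is a distribution $\nu=\sum_{a=1}^K\alpha_a\nu_a$ with all weights $\alpha_a\ge\alpha$. We call the $\nu_a$ its clusters, and assume that $\Sigma=\Cov(\nu)$ is invertible.

\begin{definition}[Connected clusters]
The clusters are \emph{$\kappa$-connected} if the image of each $\nu_a$ under $x\mapsto\Sigma^{-1/2}x$ is $\kappa$-Poincar\'e.
\end{definition}

\begin{definition}[Margin]\label{def:margin}
The mixture has \emph{margin $(\theta,\eta)$} if there are affine functions $\ell_{ab}=-\ell_{ba}$, for $a\ne b$, with $\E_\nu\ell_{ab}^2\le1$ and the following property. With probability at least $1-\eta$, a point $x$ drawn from $\nu$, whose cluster is $a$, satisfies $\ell_{ab}(x)\ge\theta$ for all $b\ne a$.
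\end{definition}

\begin{theorem}[Bizeul, Klartag and Lehec~\cite{BKL}; see also~\cite{BK}]\label{thm:kls}
Every log-concave distribution $\mu$ is $C\|\Cov(\mu)\|_{\mathrm{op}}$-Poincar\'e.
\end{theorem}

Since $\Cov(\nu_a)\preceq\Sigma/\alpha$, log-concave clusters are $O(1/\alpha)$-connected. Theorem~\ref{thm:kls} is used only to verify the Poincar\'e inequality for log-concave clusters. The earlier bound of Klartag~\cite{Kl} would give quasi-polynomial time in that case.

\paragraph{Sums of squares.} For polynomials $A,B$ we write $A\les B$ if $B-A$ is a sum of squares. We use the following standard facts.
\begin{enumerate}
\item[(S1)] Nonnegative quadratic forms, univariate polynomials and binary forms are sums of squares.
\item[(S2)] The relation $\les$ is preserved by substitution, by multiplication by a sum of squares, and by taking expectations of polynomials of bounded degree. Inequalities between sums of squares can be multiplied together.
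\item[(S3)] $(\E A)^{2k}\les\E A^{2k}$ for a random polynomial $A$. To see this, apply (S1) to the form $y^{2k}-2kyz^{2k-1}+(2k-1)z^{2k}$, substitute $y=A$ and $z=\E A$, and take expectations.
\item[(S4)] $A_1^2\cdots A_k^2\les(A_1^{2k}+\dots+A_k^{2k})/k$ (Hurwitz~\cite{Hur}).
\item[(S5)] Let $\mu$ be $\lambda$-Poincar\'e. Let $F(x)$ be a polynomial in $w$ whose coefficients are smooth functions of $x$, square integrable together with their gradients. Then $\E(F-\E F)^2\les\lambda\,\E\|\nabla_xF\|^2$. Indeed, the difference is a positive semidefinite quadratic form in the monomials of $w$.
\end{enumerate}

\section{A semidefinite program for large margin labelings}\label{sec:sdp}

\subsection{The program}

Fix points $x_1,\dots,x_n$ and an integer $m\ge1$. We consider labelings by an intersection of $m$ halfspaces, whose normals are the vector variables $w=(w_1,\dots,w_m)$. Point $i$ has a variable $p_i$, meaning that it is inside with margin $\theta$, and variables $q_{i1},\dots,q_{im}$, meaning that it is outside the $j$'th halfspace with margin $\theta$. Put $e_i=1-p_i-\sum_jq_{ij}$, which marks the exceptions, and let $\bar e$ be the average of the $e_i$. The constraints say that the following polynomials are nonnegative, for all $i$ and $j$:
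\begin{equation}\label{eq:axioms}
1-\|w_j\|^2,\quad p_i,\quad q_{ij},\quad e_i,\quad p_i-p_i^2,\quad p_i(\ip{w_j,x_i}-\theta),\quad q_{ij}(-\ip{w_j,x_i}-\theta).
\end{equation}

\begin{definition}[Certificates]
Fix a degree $D$. We write $A\lec B$ if $B-A$ is a sum of terms of the forms $(\ip{v,p}+f(w))^2$ and $f(w)^2\,G$. Here $v\in\R^n$, $f$ is a polynomial of degree at most $D$, and $G$ is one of the polynomials in~\eqref{eq:axioms}.
\end{definition}

If $A\lec B$, then $A\le B$ at every solution of the constraints. An inequality $A\les B$ in $w$ of degree at most $2D$ is a certificate, and remains one after multiplication by any polynomial in~\eqref{eq:axioms}. Also $\|w_j\|^{2k}\lec1$ for $k\le D$.

The main lemma certifies that a large margin labeling cannot split a single cluster.

\begin{lemma}[Main lemma]\label{lem:main}
Let $\lambda\ge1$, $0<\eps\le(\theta/2m\lambda)^C$ and $\gamma=18m^2\lambda/\theta^2$. There is a degree
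$D=O(m^2\lambda\theta^{-2}\log^4(1/\eps))$, with $D\ge\lambda$, for which the following holds. If $n\ge(dD)^{CD}$ points are drawn independently from a $\lambda$-regular distribution, then with probability at least $1-1/(100D)$,
\[
\frac1n\sum_i(p_i-\bar p)^2\ \lec\ \gamma(\bar e+7\eps),\qquad\text{where }\bar p=\frac1n\sum_ip_i .
\]
\end{lemma}

Our program asks for a symmetric $n\times n$ matrix $Q$ such that
\begin{equation}\label{eq:sdp}
0\preceq Q\preceq I,\qquad \tr Q\le K,\qquad \frac1n\,p^T(I-Q)p\ \lec\ \gamma(\bar e+8\eps).
\end{equation}
This is a semidefinite program in $Q$ and the Gram matrices of the certificate. Its size is $\poly(n,(md)^D)$.\footnote{We count arithmetic operations on real numbers and treat convex programs as exactly solvable. This hides no precision problem. The certificate we construct has slack $\gamma\eps$, and with high probability its coefficients are at most $n^{O(D)}$. We evaluate certificates only at points with coordinates in $[-1,1]$, so an inverse polynomial error in each coefficient is harmless.}

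\begin{corollary}\label{cor:feasible}
Draw $n\ge(dD)^{CD}$ points from a mixture of at most $K$ clusters that are $\lambda$-regular, where $\lambda\ge1/\alpha$. With probability at least $0.98$, every cluster $a$ receives $n_a\ge\alpha n/2$ points and~\eqref{eq:sdp} is feasible.
\end{corollary}

\begin{proof}
The bound on $n_a$ holds with probability $0.99$ by the Chernoff bound. Condition on the cluster of each point and apply Lemma~\ref{lem:main} to each of the at most $1/\alpha\le D$ clusters. Add the resulting certificates with weights $n_a/n$. This gives~\eqref{eq:sdp} for
\[
Q=P:=\sum_a\one_a\one_a^T/n_a ,
\]
where $\one_a\in\R^n$ is the indicator vector of cluster $a$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:main}.

\subsection{Removing the tails}

In this subsection $w$ is a single vector variable. For a map $u:\R^d\to\R^d$ we write $u_w(x)=\ip{w,u(x)}$.

\begin{lemma}\label{lem:tails}
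Let $\mu$ be $\lambda$-regular and let $J\ge1$ be an integer. There is a smooth map $u:\R^d\to\R^d$ such that, for $x\sim\mu$,
\begin{enumerate}
\item[(a)] $\E\ip{w,x-u(x)}^{2k}\les(9J^2\lambda k)^k\|w\|^{2k}$ for every integer $k\ge1$;
\item[(b)] $\E u_w^2\les2^{-J}\lambda\|w\|^2$ and $\E\|\nabla u_w\|^2\les2^{1-J}\|w\|^2$;
\item[(c)] $\E u_w^4\les5\lambda^2\|w\|^4$ and $\E\|\nabla u_w\|^4\les5\|w\|^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=\E x$, and let $y=x+\sqrt\lambda\,\xi$ for an independent standard Gaussian vector $\xi$. Define
\[
u^0(x)=x-z,\qquad \psi^j(y)=\E[u^{j-1}(x)\mid y],\qquad u^j(x)=\E_\xi\,\psi^j(x+\sqrt\lambda\,\xi),
\]
and put $u=u^J$. All of these have mean zero and finite moments.

The density of $y$ is at least a constant times $\exp(-(\|y\|+A)^2/2\lambda)$, for some $A$. By Cauchy--Schwarz, $\|\psi^j(y)\|\exp(-\|y\|^2/2\lambda+A'\|y\|)$ is therefore integrable for every $A'$. Hence $u^j$ is smooth, and $\sqrt\lambda\,\nabla u^j_w(x)=\E_\xi[\xi\,\psi^j_w(x+\sqrt\lambda\,\xi)]$. The functions $1,\xi_1,\dots,\xi_d$ are orthonormal, so Bessel's inequality gives, for almost every $x$,
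\begin{equation}\label{eq:bessel}
u^j_w(x)^2+\lambda\|\nabla u^j_w(x)\|^2\ \les\ \E_\xi\,\psi^j_w(x+\sqrt\lambda\,\xi)^2 .
\end{equation}
Here both sides are quadratic forms in $w$, so (S1) applies.

Take expectations in~\eqref{eq:bessel}. The right side becomes $\E(\psi^j_w)^2\le\E(u_w^{j-1})^2$. By the Poincar\'e inequality the left side is at least $2\,\E(u_w^j)^2$. Since $\E(u^0_w)^2\le\lambda\|w\|^2$, both parts of (b) follow.

For (c), apply (S5) to $(u^0_w)^2$. This gives
\[
\E(u_w^0)^4\ \les\ \big(\E(u^0_w)^2\big)^2+4\lambda\|w\|^2\,\E(u_w^0)^2\ \les\ 5\lambda^2\|w\|^4 .
\]
By (S3) the same bound holds for every $\psi^j_w$ and $u^j_w$. Squaring~\eqref{eq:bessel} and using (S3) gives $\lambda^2\,\E\|\nabla u_w\|^4\les\E(\psi^J_w)^4$, which proves (c).

For (a), run the following chain from $X_0\sim\mu$. Set $Y_j=X_{j-1}+\sqrt\lambda\,\xi^j$ with fresh Gaussian noise, and draw $X_j$ from the law of $x$ given $y=Y_j$. Then $u(X_0)=\E[X_J-z\mid X_0]$. The pair $(X_j,Y_j)$ has the same law as $(x,y)$, so $\tilde\xi^j=(Y_j-X_j)/\sqrt\lambda$ is also a standard Gaussian vector. Telescoping,
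\[
X_0-u(X_0)=\E\Big[\,z+\sqrt\lambda\sum_{j=1}^J(\tilde\xi^j-\xi^j)\ \Big|\ X_0\Big].
\]
There are at most $3J$ terms inside. Each term $v$ satisfies $\E\ip{w,v}^{2k}\les(\lambda k)^k\|w\|^{2k}$, because $\|z\|^2\le\lambda$ and $(2k-1)!!\le k^k$. Now apply (S3) to the conditional expectation, and again to the average of the terms. No independence between the terms is needed.
\end{proof}

\subsection{A polynomial step function}

We use the following approximation~\cite{DGJSV}. For $0<\tau,\eps<1/2$ there is a polynomial of degree $O(\tau^{-1}\log(1/\eps))$ that maps $[-1,1]$ into $[0,1]$, is at most $\eps$ on $[-1,-\tau]$, and is at least $1-\eps$ on $[\tau,1]$.

For $M\ge1$, rescale it to a polynomial $H$ on $[-2M,2M]$ whose transition lies in $[-\theta/4,\theta/4]$. Define
\[
h(s)=\frac2\theta\int_{-\theta/4}^{\theta/4}H(s+v)\,dv,\qquad g(s)=H(s+\theta/4)-H(s-\theta/4),
\]
so that $h'=2g/\theta$. These have degree at most $r=\lceil C_0M\theta^{-1}\log(1/\eps)\rceil$ for an absolute constant $C_0\ge1$. We choose
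\[
J=\lceil2\log(1/\eps)\rceil+1,\qquad M=576\,C_0\,m\lambda J^2\theta^{-1}\log(1/\eps),\qquad D=2mr .
\]
Then $D$ has the size claimed in Lemma~\ref{lem:main}, and
\begin{equation}\label{eq:param}
2^{1-J}\le\eps^2,\qquad M^2\ge288J^2\lambda mr,\qquad r\ge m+\log(1/\eps).
\end{equation}

Call a univariate polynomial $f$ \emph{tame} if $\deg f\le r$ and $|f|\le1$ on $[-M,M]$. Call it \emph{small on the right} if $|f|\le\eps$ on $[\theta/2,M]$, and \emph{small on the left} if $|f|\le\eps$ on $[-M,-\theta/2]$. The polynomials $h$, $1-h$ and $g$ are tame. Moreover $h$ is small on the left, $1-h$ is small on the right, and $g$ is small on both sides. By the extremal property of Chebyshev polynomials, every tame $f$ satisfies
\begin{equation}\label{eq:growth}
f(s)^2\le\max\{1,\rho(s)\}\quad\text{for all }s\in\R,\qquad\text{where }\rho(s)=(2s/M)^{2r}.
\end{equation}

Let $u$ be the map from Lemma~\ref{lem:tails}. For each $x$, define the following polynomials in $w$:
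\[
s_j=\ip{w_j,x-u(x)},\qquad R=\prod_{j=1}^m(1+\rho(s_j))-1,\qquad
Z=R+\frac{4M}\theta(\eps^2+R^2)+\frac4{\theta^2}\sum_ju_{w_j}(x)^2 .
\]
Both $R$ and $Z$ are sums of squares of degree at most $2D$. The polynomial $Z$ collects all our error terms.

\begin{claim}\label{cl:Z}
$\E R\lec\eps^2$, $\ \E R^2\lec\eps^2$ and $\E Z\lec\eps$.
\end{claim}

\begin{proof}
For $1\le k\le2m$, Lemma~\ref{lem:tails}(a) and~\eqref{eq:param} give
\[
\E\rho(s_j)^k\ \les\ (36J^2\lambda rk/M^2)^{rk}\|w_j\|^{2rk}\ \lec\ 4^{-r}.
\]
The polynomial $2R+R^2=\prod_j(1+\rho(s_j))^2-1$ is a sum of fewer than $4^m$ products, each with between $1$ and $2m$ factors $\rho(s_j)$. By (S4), $\E[2R+R^2]\lec4^{m-r}\le\eps^2$. Together with Lemma~\ref{lem:tails}(b) this gives $\E Z\lec\eps^2(1+8M/\theta+4m\lambda/\theta^2)$. This is at most $\eps$ when the constant $C$ in Lemma~\ref{lem:main} is large enough.
\end{proof}

\begin{claim}\label{cl:product}
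Let $f_1,\dots,f_m$ be tame and let $\Pi=\prod_lf_l(s_l)$. Then $\Pi^2\les1+R$ for every $x$. At $x=x_i$ the following hold.
\begin{enumerate}
\item[(a)] If $f_j$ is small on the right for some $j$, then $p_i\Pi^2\lec p_iZ$.
\item[(b)] If $f_j$ is small on the left, then $q_{ij}\Pi^2\lec q_{ij}Z$.
\end{enumerate}
\end{claim}

\begin{proof}
By~\eqref{eq:growth} and (S1), $f_l(s_l)^2\les1+\rho(s_l)$. Multiplying these gives the first statement. It also gives
\begin{equation}\label{eq:onefactor}
\Pi^2\ \les\ f_j(s_j)^2+(1+\rho(s_j))\Big(\prod_{l\ne j}(1+\rho(s_l))-1\Big)\ \les\ f_j(s_j)^2+R .
\end{equation}
We prove (a); part (b) is its mirror image. Write $s=s_j$, $t=\ip{w_j,x_i}$, $f=f_j(s)$ and $\Gamma=(4M/\theta)(\eps^2+\rho(s)^2)$. We have the identity
\[
\frac{4(t-s)^2}{\theta^2}+\Gamma-f^2=\Big(\frac{2(t-s)}\theta-f^2\Big)^2+\frac4\theta f^2\,(t-\theta)+\Big[\Gamma+3f^2-f^4-\frac{4sf^2}\theta\Big].
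\]
The bracket is a polynomial in $s$ alone, and it is nonnegative:
\begin{itemize}
\item For $-M\le s\le\theta/2$ we have $f^4\le f^2$ and $4sf^2/\theta\le2f^2$.
\item For $\theta/2\le s\le M$ we have $f^4\le f^2$ and $4sf^2/\theta\le4M\eps^2/\theta$.
\item For $|s|\ge M$ we have $f^4\le\rho(s)^2$ and $4|s|f^2/\theta\le(2M/\theta)\rho(s)^2$.
\end{itemize}
So the bracket is a sum of squares. After multiplying the identity by $p_i$, every term on the right is allowed in a certificate. Finally $t-s=u_{w_j}(x_i)$ and $\rho(s)^2\les R^2$, so~\eqref{eq:onefactor} gives $p_i\Pi^2\lec p_iZ$.
\end{proof}

\subsection{Proof of the main lemma}

Define the smoothed label $F$, and polynomials $G_j$ that describe its gradient:
\[
F=\prod_{j=1}^mh(s_j),\qquad G_j=g(s_j)\prod_{l\ne j}h(s_l),\qquad\text{so that}\quad\nabla_xF=\frac2\theta\sum_jG_j\,(w_j-\nabla u_{w_j}).
\]
We write $\avg$ for the average over the sample. The proof of the next claim is routine and appears in Appendix~\ref{app:sampling}.

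\begin{claim}\label{cl:sampling}
With probability at least $1-1/(100D)$, each of the polynomials $A=Z$, $A=G_j^2$ and $A=(F-\E F)^2$ satisfies $\pm(\avg A-\E A)\lec\eps$.
\end{claim}

Assume this event. By Claim~\ref{cl:Z}, $\avg Z\lec2\eps$.

\begin{claim}\label{cl:label}
$\avg\,(p_i-F(x_i))^2\lec2m^2\eps+\bar e$, and $\E G_j^2\lec3\eps+\bar e$ for every $j$.
\end{claim}

\begin{proof}
Fix $x=x_i$. We have
\[
(p_i-F)^2=p_i(1-F)^2+\sum_jq_{ij}F^2+e_iF^2-(p_i-p_i^2).
\]
Write $1-F=\sum_j(1-h(s_j))\prod_{l<j}h(s_l)$. Cauchy--Schwarz and Claim~\ref{cl:product}(a) give $p_i(1-F)^2\lec m^2p_iZ$. Claim~\ref{cl:product} also gives $q_{ij}F^2\lec q_{ij}Z$ and $e_iF^2\lec e_i(1+Z)$. Since $p_i+\sum_jq_{ij}+e_i=1$, we get $(p_i-F)^2\lec m^2Z+e_i$. Averaging gives the first statement.

In $G_j$ the factor $g(s_j)$ is small on the right, and every factor is small on the left. So $p_iG_j^2\lec p_iZ$, $\ q_{il}G_j^2\lec q_{il}Z$ for all $l$, and $e_iG_j^2\lec e_i(1+Z)$. Adding these gives $G_j^2\lec Z+e_i$. Now average and apply Claim~\ref{cl:sampling}.
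\end{proof}

\begin{claim}\label{cl:variance}
$\E(F-\E F)^2\lec8m^2\lambda\theta^{-2}(\bar e+7\eps)$.
\end{claim}

\begin{proof}
Lemma~\ref{lem:tails} provides the integrability needed in (S5). Put $V_j=\|\nabla u_{w_j}\|^2$. By (S5) and Cauchy--Schwarz,
\[
\E(F-\E F)^2\ \les\ \frac{8m\lambda}{\theta^2}\sum_j\E\big[G_j^2\|w_j\|^2+G_j^2V_j\big].
\]
For the first term, $\|w_j\|^2\,\E G_j^2\lec\E G_j^2\lec3\eps+\bar e$. For the second,
\[
G_j^2V_j\ \les\ (1+R)V_j\ \les\ V_j+\frac{R^2}{2\eps}+\frac{\eps V_j^2}2 .
\]
By Lemma~\ref{lem:tails}(b,c) and Claim~\ref{cl:Z}, its expectation is $\lec\eps^2+\eps/2+5\eps/2\le4\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Each of the first two steps below adds squares of the allowed form:
\begin{align*}
\avg\,(p_i-\bar p)^2&\lec\avg\,(p_i-\E F)^2\lec2\avg\,(p_i-F(x_i))^2+2\avg\,(F-\E F)^2\\
&\lec4m^2\eps+2\bar e+2\eps+16m^2\lambda\theta^{-2}(\bar e+7\eps)\ \lec\ \gamma(\bar e+7\eps).
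\end{align*}
The third step uses Claims~\ref{cl:sampling}, \ref{cl:label} and~\ref{cl:variance}.
\end{proof}

\section{Clustering algorithm}\label{sec:cluster}

\subsection{Connected clusters}

\begin{theorem}\label{thm:main}
Let $\nu$ be a mixture of $K\ge2$ clusters that are $\kappa$-connected, with weights at least $\alpha$ and margin $(\theta,\eta)$. Put $\lambda=4(\kappa+1/\alpha)$. There is
\[
D=O\Big(\frac{K^2\lambda}{\theta^2}\,\log^4\frac\lambda{\theta\delta}\Big)
\]
for which the following holds. Given $n\ge(dD)^{CD}$ unlabeled samples, Algorithm~\ref{alg} runs in time $\poly(n)$. With probability at least $0.95$ it labels all but a fraction
\[
\delta+O\Big(\frac{K^3\lambda}{\alpha^2}\cdot\frac\eta{\theta^2}\Big)
\]
of them correctly, up to a renaming of the clusters.
\end{theorem}

\begin{algorithm}[h]
\caption{Clustering with a margin}\label{alg}
\begin{algorithmic}
\STATE {\bf Input:} Unlabeled samples $x_1,\dots,x_n$, and $O(d^2\lambda^2)$ additional ones
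\STATE $\hat S\leftarrow$ the second moment matrix of $(x,1)\in\R^{d+1}$ over the additional samples
\STATE $z_i\leftarrow\sqrt2\,\hat S^{-1/2}(x_i,1)$ for all $i$
\STATE $Q\leftarrow$ a solution of~\eqref{eq:sdp} for $z_1,\dots,z_n$, with $m=K-1$ and $\eps=(\theta\delta/\lambda)^C$
\STATE {\bf return:} a constant factor approximate $K$-means clustering~\cite{JV} of the rows of $Q$
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{cl:position}
With probability at least $0.99$, the vector $z=\sqrt2\,\hat S^{-1/2}(x,1)$ satisfies $I\preceq\E_\nu zz^T\preceq4I$. In that case the clusters of $z$ are $\lambda$-regular, and each $\ell_{ab}(x)$ equals $\ip{w^*_{ab},z}$ for some $\|w^*_{ab}\|\le1$.
\end{claim}

\begin{proof}
Let $z'$ be any affine image of $x$ with $\E_\nu z'z'^T\preceq AI$. Then $\Cov_\nu(z')\preceq AI$, so by the chain rule each cluster of $z'$ is $A\kappa$-Poincar\'e. Its mean has squared norm at most $A/\alpha$.

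Apply this first to $S^{-1/2}(x,1)$, where $S$ is the true second moment matrix. By Lemma~\ref{lem:tails}(a,c) with $J=1$, its coordinates have fourth moments $O(\lambda^2)$. So $\E\|S^{-1/2}\hat SS^{-1/2}-I\|_F^2$ is $O(d^2\lambda^2)$ divided by the number of additional samples. Hence $S/2\preceq\hat S\preceq2S$ with probability $0.99$, which is the first statement. Regularity follows by taking $A=4$. Finally, $\|w^*_{ab}\|^2\le\E\ell_{ab}^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the events of Claim~\ref{cl:position} and Corollary~\ref{cor:feasible}. Call a sample \emph{bad} if it violates the condition in Definition~\ref{def:margin}. With probability at least $0.99$ the fraction of bad samples is at most $\eta+\eps$. Put $\zeta=\gamma(\eta+9\eps)$.

Fix a cluster $a$, and index the $m$ halfspaces by $b\ne a$. We exhibit a solution of~\eqref{eq:axioms}. Let $w_b=w^*_{ab}$. Set $p_i=1$ for the good samples of cluster $a$, and $q_{ib}=1$ for the good samples of cluster $b$. Set all other variables to zero, so that $e_i=1$ exactly on the bad samples. By~\eqref{eq:sdp}, $p^T(I-Q)p\le\zeta n$. Since $\|\one_a-p\|^2\le\zeta n$, we get $\one_a^T(I-Q)\one_a\le4\zeta n$.

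Let $P$ be as in Corollary~\ref{cor:feasible}. Using $\tr Q^2\le K=\tr P$,
\[
\|Q-P\|_F^2\le2\tr\big((I-Q)P\big)=2\sum_a\frac{\one_a^T(I-Q)\one_a}{n_a}\le\frac{16K\zeta}\alpha .
\]

The rounding step is standard~\cite{LR}. The matrix $P$ has $K$ distinct rows. So $K$-means returns a matrix $\hat Q$ with at most $K$ distinct rows and $\|\hat Q-P\|_F^2=O(K\zeta/\alpha)$. Call $i$ \emph{far} if the $i$'th rows of $\hat Q$ and $P$ have squared distance at least $1/(2n)$. There are $O(nK\zeta/\alpha)$ far indices. Rows of $P$ from different clusters have squared distance at least $2/n$. Thus two indices from different clusters, neither of them far, receive different labels.

If fewer than $\alpha n/2$ indices are far, every cluster contains one that is not. As there are only $K$ labels, all indices that are not far are then labeled correctly. Otherwise $K\zeta/\alpha^2=\Omega(1)$. In both cases the fraction of errors is $O(K\zeta/\alpha^2)$. Since $K\le1/\alpha\le\lambda$, the choice of $\eps$ gives the stated bound.
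\end{proof}

\subsection{Log-concave clusters}

In Theorem~\ref{thm:main} the accuracy enters the exponent of $d$. For log-concave clusters we can remove it from there, by repeatedly training a supervised classifier on our own labels.

\begin{theorem}\label{thm:lc}
Let $\nu$ be a mixture of log-concave clusters with weights at least $\alpha$ and margin $(\theta,0)$. Using $d^{\poly(1/\alpha\theta)}\poly(1/\delta)$ unlabeled samples and time, one can compute a classifier that, with probability at least $0.9$, has error at most $\delta$ under $\nu$, up to a renaming of the clusters.
\end{theorem}

We work with the vector $z$ of Claim~\ref{cl:position}. Put $B=2/\sqrt\alpha$ and $\beta=\theta/4B$. Under every cluster, $\E\ip{w,z}^2\le B^2$ whenever $\|w\|\le1$.

Let $W$ range over families of vectors $w_{ab}=-w_{ba}$ of norm at most $1$. The classifier of $W$ outputs $a$ if $\ip{w_{ab},z}>0$ for all $b\ne a$, and outputs anything if there is no such $a$. The \emph{loss} of $W$ on a point $z$ with label $a$ is $\sum_{b\ne a}\max\{0,\theta-\ip{w_{ab},z}\}$. It is convex in $W$. Let $L(W)$ be its expectation under the true labels, so that $L(W^*)=0$.

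\begin{claim}\label{cl:super}
The classifier of $W$ has error at most $K\,(4L(W)/\alpha\theta)^{1+\beta}$.
\end{claim}

\begin{proof}
We may assume $4L(W)\le\alpha\theta$. Let $\Psi$ be the distribution function of $\ip{w_{ab},z}$ under cluster $a$. It is log-concave. By Markov's inequality, $\Psi(\theta/2)\le2L(W)/\alpha\theta$ and $\Psi(2B)\ge1/2$. Since $\theta/2=\beta\cdot2B$, we have $\Psi(\theta/2)\ge\Psi(0)^{1-\beta}\Psi(2B)^\beta$. Hence $\Psi(0)\le(4L(W)/\alpha\theta)^{1+\beta}$. Sum over $b$ and average over $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
We use two standard estimates. First, for any fixed rule of labeling the points, the empirical loss on $N$ samples differs from its expectation by $O(K^2\sqrt{d/N})$ uniformly in $W$, in expectation. This follows from symmetrization and contraction~\cite{LT}. Second, log-concave variables have exponential tails~\cite{LV}. So $\E[|\ip{w,z}|\,\one_{\mathcal E}]=O(B\zeta\log(1/\zeta))$ for every $\|w\|\le1$ and every event $\mathcal E$ of probability at most $\zeta\le1/2$.

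Suppose we have a classifier with error at most $\zeta$. Use it to label $\poly(d,K,1/\zeta)$ fresh samples, and let $W$ minimize the empirical loss. By the second estimate, the wrong labels change every expected loss by $O(K^2B\zeta\log(1/\zeta))$. By the first, with probability at least $1-\zeta$ sampling changes it by at most $\zeta$. Comparing with $W^*$ gives $L(W)=O(K^2B\zeta\log(1/\zeta))$. By Claim~\ref{cl:super}, the new error is at most
\[
\zeta\cdot\zeta^\beta\cdot K\big(CK^2B\log(1/\zeta)/\alpha\theta\big)^2 .
\]
This is at most $\zeta/2$ whenever $\zeta\le\zeta_0:=(\alpha\theta/2)^{C/\beta}$. So $O(\log(1/\delta))$ rounds reduce the error from $\zeta_0$ to $\delta$, and their failure probabilities add up to at most $2\zeta_0$.

To start, apply Theorem~\ref{thm:main} with $\kappa=O(1/\alpha)$ and accuracy $\zeta_0^2$. Since $\log(1/\zeta_0)=\poly(1/\alpha\theta)$, this takes time $d^{\poly(1/\alpha\theta)}$. Minimize the empirical loss with the resulting labels. With probability $0.99$ the second moment matrix of the sample is at most $8I$. Then, by Cauchy--Schwarz, the wrong labels change each empirical loss by $O(K^2\zeta_0)$. Applying the first estimate to the true labels gives $L(W)=O(K^2\zeta_0)$ with probability $0.99$. By Claim~\ref{cl:super} the error is at most $\zeta_0$.
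\end{proof}

\begin{corollary}\label{cor:slab}
Let $\mu$ be any log-concave density on $\R^d$. Let $\nu$ be $\mu$ conditioned on the complement of an unknown slab, where the slab and each of its two sides have mass at least $\eps$. From unlabeled samples of $\nu$, a halfspace that separates the two sides with error at most $\delta$ can be found with probability $0.9$ in time $d^{\poly(1/\eps)}\poly(1/\delta)$.
\end{corollary}

\begin{proof}
The two sides are log-concave clusters of weight at least $\eps$. Let $t$ be the affine function that vanishes on the middle hyperplane of the slab and has $\Var_\mu t=1$. Its density is at most $1$~\cite{LV}, so $|t|\ge\eps/2$ outside the slab. By Chebyshev's inequality, $(\E_\mu t)^2\le1/\eps$. Therefore $\E_\nu t^2\le(1+1/\eps)/2\eps\le\eps^{-2}$, and $\eps t$ shows that the margin is $(\eps^2/2,0)$. Apply Theorem~\ref{thm:lc}.
\end{proof}

\section{Approximation scheme for FHP}\label{sec:fhp}

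Here the components of the mixture need not be separated, and there may be many good hyperplanes. We normalize the variance of the data, and not its radius.

\begin{theorem}\label{thm:fhp}
Let $\nu$ be a mixture of log-concave distributions with weights at least $\alpha$ and $\E_\nu xx^T\preceq I$. There is $D=O(\alpha^{-1}\theta^{-2}\log^4(1/\alpha\theta\delta))$ and a $\poly(n)$ time algorithm such that, with probability at least $0.9$ over $n\ge(dD)^{CD}$ samples, the following holds. If the optimum of~\eqref{eq:fhp} is at least $\theta$, the algorithm outputs a unit vector $w$ with $|\ip{w,x_i}|\ge(1-\delta)\theta$ for at least $(1-\delta)n$ of the points.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:kls} the components are $\lambda$-regular with $\lambda=O(1/\alpha)$. Put $\zeta=(\delta^2\theta/10)^2$. Solve~\eqref{eq:sdp} with $m=1$, $K=\lfloor1/\alpha\rfloor$, and $\eps=(\alpha\theta\delta)^C$ so small that $8\gamma\eps\le\zeta$. With probability at least $0.9$ it is feasible and the second moment matrix of the sample is at most $2I$. Let $V$ be spanned by the eigenvectors of $Q$ with eigenvalue at least $1/2$. Then $\dim V\le2K$.

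Let $w^*$ be optimal, and let $p$ be the indicator vector of its positive side. These extend to a solution of~\eqref{eq:axioms} with $\bar e=0$. So $p^T(I-Q)p\le\zeta n$, and the squared distance from $p$ to $V$ is at most $2\zeta n$.

Enumerate a $\sqrt{\zeta n}$-net of the ball of radius $\sqrt n$ in $V$. It has $(3/\sqrt\zeta)^{2K}=\poly(n)$ points. Threshold each of them at $1/2$ to get a labeling $y\in\{\pm1\}^n$. One net point has squared distance at most $3\zeta n$ from $p$, so its labeling differs from that of $w^*$ on at most $12\zeta n$ points.

For each labeling, minimize $\avg\max\{0,\theta-y_i\ip{w,x_i}\}$ over $\|w\|\le1$, and keep the best $w$ overall. For the labeling just described, $w^*$ pays at most $2|\ip{w^*,x_i}|$ on each wrong label and nothing elsewhere. By Cauchy--Schwarz its value is at most $2\sqrt{24\zeta}\le\delta^2\theta$. So the best $w$ has value at most $\delta^2\theta$, and by Markov's inequality $y_i\ip{w,x_i}\ge(1-\delta)\theta$ for all but $\delta n$ points. Scaling $w$ to unit length only increases these margins.
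\end{proof}

\section{Hardness for statistical query algorithms}\label{sec:hard}

A statistical query algorithm accesses $\nu$ by choosing functions $f:\R^d\to[-1,1]$ and receiving $\E_\nu f$ up to an adversarial error $\tau$, called the tolerance~\cite{Kearns}. Simulating such a query takes about $1/\tau^2$ samples.

\begin{theorem}\label{thm:sq}
Let $\theta\le c$ and $d\ge\theta^{-6}$. Consider a statistical query algorithm that, with probability at least $1/2$, outputs a classifier of error at most $1/4$ for every mixture in one of the following families.
\begin{enumerate}
\item[(a)] Isotropic mixtures of two $3$-connected clusters with equal weights and margin $(\theta,0)$.
\item[(b)] Those mixtures in (a) that arise by deleting an interval of mass $\Theta(\theta)$ from one factor of a rotated product of symmetric log-concave densities.
\end{enumerate}
Then it makes $2^{c\sqrt d}$ queries, or it uses tolerance at most $d^{-c/\theta^2}$ in case (a) and at most $d^{-c/\theta^{2/3}}$ in case (b).
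\end{theorem}

We first cut a gap in the Gaussian without changing its low moments. We then hide this distribution in an unknown direction.

\subsection{A gap that moments do not see}

Let $\varphi$ be the standard normal density and let $T=(-\theta,\theta)$.

\begin{lemma}\label{lem:gap}
Let $k\ge2$ and $\omega=\sqrt{2k+5}$, and suppose $\theta\omega\le1/8$. There is a smooth even function $\psi$ with $|\psi|\le1/2$ such that $A=(1+\psi)\varphi\,\one_{\R\setminus T}$ is a probability density with the same first $k$ moments as $\varphi$. If $\theta\omega^3\le1/8$, then $(1+\psi)\varphi$ is log-concave.
\end{lemma}

\begin{proof}
Let $\mathcal H_k$ be the space of products of $\varphi$ with polynomials of degree at most $k$, with the norm of $L^2(\R)$. It is spanned by eigenfunctions of $-d^2/dt^2+t^2$ with eigenvalues at most $2k+1$. So every $f\in\mathcal H_k$ has $\|f'\|_2^2\le(2k+1)\|f\|_2^2$. Also $f'\in\mathcal H_{k+1}$ and $\|f\|_\infty^2\le\|f\|_2\|f'\|_2$. It follows that
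\begin{equation}\label{eq:bern}
\|f^{(j)}\|_\infty\le\omega^{j+1/2}\|f\|_2\qquad(f\in\mathcal H_k,\ j=0,1,2).
\end{equation}
In particular $\int_Tf^2\le2\theta\omega\|f\|_2^2\le\|f\|_2^2/2$, so integration over $\R\setminus T$ defines an inner product on $\mathcal H_k$. Hence there is a unique $\psi\in\mathcal H_k$ with
\[
\int_{\R\setminus T}\psi f=\int_Tf\qquad\text{for all }f\in\mathcal H_k .
\]
This equation says that $A$ and $\varphi$ have the same moments of orders $0,\dots,k$. By uniqueness $\psi$ is even.

Taking $f=\psi$ gives $\|\psi\|_2^2/2\le2\theta\omega^{1/2}\|\psi\|_2$. By~\eqref{eq:bern}, $|\psi|\le4\theta\omega\le1/2$ and $|\psi''|\le4\theta\omega^3$. If the last quantity is at most $1/2$, the second derivative of $\ln((1+\psi)\varphi)$ is at most $\psi''/(1+\psi)-1\le0$.
\end{proof}

\subsection{Hiding the direction}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Take the largest $k$ with $\theta\omega\le1/8$ in case (a), and with $\theta\omega^3\le1/8$ in case (b). Then $k=\Theta(\theta^{-2})$ or $k=\Theta(\theta^{-2/3})$ respectively, and $k\le d^{1/3}$. For a unit vector $v$, let $\nu_v$ have density $A$ along $v$ and be an independent standard Gaussian on $v^\perp$.

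This distribution is isotropic. Its two sides have equal weights and margin $(\theta,0)$. A Gaussian conditioned on a halfspace is $1$-Poincar\'e, and multiplying a density by a function with values in $[1/2,3/2]$ changes the constant by a factor of at most $3$~\cite{BGL}. So both sides are $3$-connected, and by Lemma~\ref{lem:gap} $\nu_v$ belongs to the required family.

By the probabilistic method there is a set $\mathcal V$ of $2^{\Omega(\sqrt d)}$ unit vectors with pairwise inner products at most $d^{-1/4}$ in absolute value. We work in $L^2$ of the standard Gaussian. Let $1+a_v$ be the density of $\nu_v$ with respect to it, and let $b_v=(1+a_v)\sign\ip{v,x}$. Then $|a_v|\le1$ and $|b_v|\le2$. As functions of $\ip{v,x}$, $a_v$ is orthogonal to polynomials of degree at most $k$, and $b_v$ is orthogonal to constants. Expanding in Hermite polynomials as in~\cite{DKS}, for distinct $v,v'\in\mathcal V$ we get
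\[
|\ip{a_v,a_{v'}}|\le d^{-(k+1)/4},\qquad|\ip{b_v,b_{v'}}|\le4d^{-1/4}.
\]

Suppose some functions have norms at most $2$ and pairwise inner products at most $\tau^2/2$ in absolute value. Then a function of norm at most $1$ has correlation at least $\tau$, in absolute value, with at most $8/\tau^2$ of them. Indeed, if there are $N$ such functions, a signed sum of them shows that $N^2\tau^2\le4N+N^2\tau^2/2$.

Put $\tau=\sqrt2\,d^{-(k+1)/8}$, and suppose the algorithm makes $N'$ queries, all with tolerance at least $\tau$. Fix its random choices and answer every query with its Gaussian expectation. These answers are valid for all but $8N'/\tau^2$ of the vectors in $\mathcal V$. They lead to one classifier $f:\R^d\to\{\pm1\}$. If $f$ has error at most $1/4$ for $\nu_v$, up to swapping labels, then $|\ip{f,b_v}|\ge1/2$. This holds for at most $32$ vectors.

So for uniformly random $v\in\mathcal V$ the success probability is at most $(8N'/\tau^2+32)/|\mathcal V|$. Since $1/\tau^2=2^{o(\sqrt d)}$, success with probability $1/2$ requires $N'=2^{\Omega(\sqrt d)}$.
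\end{proof}

\section{Discussion}

For a fixed number of connected clusters, our upper bound and the statistical query lower bound agree on the exponent $1/\theta^2$ up to logarithmic factors. For log-concave clusters we have not determined the exponent. At fixed accuracy our bounds place it between $\theta^{-2/3}$ and $\tilde O(\theta^{-2})$, and an improvement of the algorithm would have to use more than the Poincar\'e inequality. We also do not know whether the polynomial dependence on $1/\delta$ in Theorem~\ref{thm:lc} extends to all connected clusters, or whether Theorem~\ref{thm:sq} has a counterpart for general algorithms under a standard hardness assumption.

\begin{thebibliography}{99}
\small
\bibitem{Xu} L.~Xu, J.~Neufeld, B.~Larson and D.~Schuurmans. Maximum margin clustering. NIPS 2004.
\bibitem{KLLSW} Z.~Karnin, E.~Liberty, S.~Lovett, R.~Schwartz and O.~Weinstein. On the furthest hyperplane problem and maximal margin clustering. arXiv, 2011.
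\bibitem{KSV} R.~Kannan, H.~Salmasian and S.~Vempala. The spectral method for general mixture models. COLT 2005.
\bibitem{AM} D.~Achlioptas and F.~McSherry. On spectral learning of mixtures of distributions. COLT 2005.
\bibitem{HL} S.~Hopkins and J.~Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.
\bibitem{KSS} P.~Kothari, J.~Steinhardt and D.~Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.
\bibitem{LL} J.~Li and A.~Liu. Clustering mixtures with almost optimal separation in polynomial time. STOC 2022.
\bibitem{BV} S.~C.~Brubaker and S.~Vempala. Isotropic PCA and affine-invariant clustering. FOCS 2008.
\bibitem{BDJKKV} A.~Bakshi, I.~Diakonikolas, H.~Jia, D.~Kane, P.~Kothari and S.~Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. STOC 2022.
\bibitem{BKRTV} A.~Bakshi, P.~Kothari, G.~Rajendran, M.~Tulsiani and A.~Vijayaraghavan. Efficient certificates of anti-concentration beyond Gaussians. arXiv:2405.15084.
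\bibitem{CV} X.~Cao and S.~Vempala. Contrastive moments: unsupervised halfspace learning in polynomial time. NeurIPS 2023.
\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, Theorem~1.1. The proof builds on a criterion of Song and Zhang.
\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.
\bibitem{KKK} S.~Karmalkar, A.~Klivans and P.~Kothari. List-decodable linear regression. NeurIPS 2019.
\bibitem{RY} P.~Raghavendra and M.~Yau. List decodable learning via sum of squares. SODA 2020.
\bibitem{Sto} A.~Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
\bibitem{BiK} P.~Bizeul and B.~Klartag. Polynomial approximation in $L^2$ of the double exponential via complex analysis. arXiv:2502.07448.
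\bibitem{LST} Y.~T.~Lee, R.~Shen and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
\bibitem{CCSW} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. COLT 2022.
\bibitem{LZ} T.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. Ast\'erisque 157--158, 1988.
\bibitem{DKS} I.~Diakonikolas, D.~Kane and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{Kl} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. Ars Inveniendi Analytica, 2023.
\bibitem{Hur} A.~Hurwitz. \"Uber den Vergleich des arithmetischen und des geometrischen Mittels. J.~Reine Angew.\ Math.\ 108, 1891.
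\bibitem{DGJSV} I.~Diakonikolas, P.~Gopalan, R.~Jaiswal, R.~Servedio and E.~Viola. Bounded independence fools halfspaces. SIAM J.~Comput.\ 39, 2010.
\bibitem{JV} K.~Jain and V.~Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. J.~ACM 48, 2001.
\bibitem{LR} J.~Lei and A.~Rinaldo. Consistency of spectral clustering in stochastic block models. Ann.\ Statist.\ 43, 2015.
\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{LV} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. Random Structures Algorithms 30, 2007.
\bibitem{Kearns} M.~Kearns. Efficient noise-tolerant learning from statistical queries. J.~ACM 45, 1998.
\end{thebibliography}

\appendix

\section{Proof of Claim~\ref{cl:sampling}}\label{app:sampling}

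For a polynomial $A$ in $w$, let $|A|_1$ be the sum of the absolute values of its coefficients. We first show that $\pm A\lec|A|_1$ whenever $\deg A\le2D$. For a coordinate $v$ of $w_j$, the polynomial $1-v^2$ is $1-\|w_j\|^2$ plus a sum of squares. Removing one variable at a time gives $f^2\lec1$ for every monomial $f$ of degree at most $D$. A monomial of degree at most $2D$ is a product $f_1f_2$ of two such monomials, and $\pm f_1f_2\les(f_1^2+f_2^2)/2\lec1$.

It remains to bound $|\avg A-\E A|_1$ for the $m+2$ polynomials in the claim. The norm $|\cdot|_1$ is submultiplicative, and $|s_j|_1\le\sqrt d\,\|x-u(x)\|$. A tame polynomial is bounded by $1$ on $[-1,1]$, so the absolute values of its coefficients sum to $2^{O(r)}$. The quantities $m,\lambda,J,M,1/\theta$ and $\log(1/\eps)$ are all at most $D$. By Lemma~\ref{lem:tails}(a,c), applied to the coordinate vectors,
\[
\E\|x-u(x)\|^{4D}\le(18dJ^2\lambda D)^{2D},\qquad\E\|u(x)\|^4\le5d^2\lambda^2 .
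\]
Consequently $\E|A|_1^2\le(dD)^{O(D)}$ for each of our polynomials. There are $(dD)^{O(D)}$ monomials, so bounding the variance of each coefficient gives
\[
\E\,|\avg A-\E A|_1\le(dD)^{O(D)}/\sqrt n .
\]
For $n\ge(dD)^{CD}$ with $C$ large enough, this is at most $\eps/(100D(m+2))$. Markov's inequality and a union bound complete the proof. \qed

\end{document}
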